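\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand{\z}{\zeta}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\J}{\mathsf J}
\newcommand{\dd}{\mathsf d}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\JK}{\operatorname{JK}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newenvironment{rmk}{\par\medskip\noindent\textbf{Remark}.}{\par\medskip}
\newenvironment{exm}{\par\medskip\noindent\textbf{Example}.}{\par\medskip}

\title{TBA type equations and multi-centre bound states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
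\begin{abstract}
We determine the $L^2$ ground states of Denef's supersymmetric quantum mechanics of $n$ dyons, for all $n$ and all electromagnetic pairings. The supercharge is essentially self-adjoint, and away from the walls its kernel is the interior cohomology of a moduli space of quiver representations. For acyclic quivers this proves the Higgs--Coulomb correspondence at the level of states. In the presence of oriented cycles it settles the quantisation of scaling solutions in this model. We also compute the Witten index, including the continuous spectrum. It is the non-relativistic limit of the sum of instanton corrections in the Thermodynamic Bethe Ansatz type equation of Gaiotto, Moore and Neitzke.
\end{abstract}
\maketitle

\section{Introduction}

The hyperk\"ahler metrics of Gaiotto, Moore and Neitzke \cite{gmn} are assembled from the iterative solution of a Thermodynamic Bethe Ansatz (TBA) type equation. Take charges indexed by $I=\{1,\dots,n\}$, with integral skew-symmetric pairings $\kappa_{ij}$ and central charges $Z_i$. Subsets of $I$ used as subscripts will denote sums, as in $Z_A$ or $\kappa_{AB}$. An instanton correction in which each charge occurs once is indexed by a tree $T$ whose vertices are the blocks of a partition $P$ of $I$. Without the kernel attached to the root, it reads
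\begin{equation}\label{correction}
\G_T=\int\prod_{A\in P}\frac{d\z_A}{\z_A}\,e^{\pi R(Z_A/\z_A+\bar Z_A\z_A)}\prod_{\{A,B\}\in T}\frac{\kappa_{AB}}{4\pi i}\,\frac{\z_A+\z_B}{\z_A-\z_B},
\end{equation}
where $\z_A$ runs from $0$ to $\infty$ along $\R_{<0}Z_A$. These integrals jump on walls of marginal stability. Filippini and Stoppa \cite{fs} showed that the jumps add up, to leading order, to the tropical counts $N^{\rm trop}({\bf w})$.

The physical explanation of such jumps is a statement in spectral theory. The integer which appears should be the number of bound states of $n$ dyons that cease to be normalisable at the wall. The integrals \eqref{correction} should be the contribution of the scattering states to a Witten index, as conjectured by Alexandrov, Moore, Neitzke and Pioline \cite{amnp}. Near a wall the dyons move slowly, and they are described by a Dirac type operator on the configuration space of $n$ points in $\R^3$, introduced by Denef \cite{denef}. He predicted that, for an acyclic quiver, its $L^2$ kernel (the ``Coulomb branch'' states) is the cohomology of a quiver moduli space (the ``Higgs branch'' states). Our aim is to prove these statements for Denef's operator.

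For $n=2$ the problem is solved by separation of variables \cite{dv,denef,pioline}. For larger $n$ the index of the bound states has been computed by physical localisation arguments \cite{mps,kpwy}, and the resulting formulae have been matched with the wall-crossing formula \cite{sen}. Recently Pioline and Raj \cite{pr} obtained the contribution of the continuum by localising the path integral. These arguments compute an index rather than the states, and they leave aside the singularities of the operator at multiple collisions. The singularities matter most when the quiver has oriented cycles. Several particles can then collide at zero energy (these are the ``scaling solutions''), and the fixed point formula of \cite{mps} has to be corrected by a prescription, the minimal modification hypothesis. Lee, Wang and Yi \cite{lwy} conjectured a cohomological description of the Coulomb branch states in this situation. We do not know of an earlier rigorous treatment of the operator for general $n$.

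Fix masses $m_i>0$ and real parameters $c_i$ with $c_I=0$. The supercharge $D$, defined in section \ref{chargeSection}, is a first order operator on the space of configurations $(x_i)$ of distinct points in $\R^3$, modulo translations. Its square has the form
\begin{equation*}
H=\sum_i\frac1{m_i}\big(\nabla_i^*\nabla_i+U_i^2\big)+\text{spin terms},\qquad U_i=c_i-\sum_{j\ne i}\frac{\kappa_{ij}}{2|x_i-x_j|},
\end{equation*}
where $\nabla$ has a Dirac monopole of charge $\kappa_{ij}$ along $x_i=x_j$. The operator $H$ commutes with the rotation group $SU(2)_J$ and with an R-symmetry group $SU(2)_R$. We write $J_3,R_3$ for their Cartan generators, and $\HH$ for the $L^2$ kernel of $D$.

We call $c$ \emph{generic} if $c_A\neq0$ for all $\emptyset\ne A\subsetneq I$. Consider the quiver with $\max(\kappa_{ij},0)$ arrows $i\to j$. Let $M$ be the moduli space of its representations of dimension $(1,\dots,1)$ such that $c_A<0$ for the support $A$ of every nonzero proper subrepresentation. This is a smooth variety, projective if the quiver is acyclic. Its \emph{interior cohomology} is
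\begin{equation*}
H^*_!(M)=\operatorname{Im}\big(H^*_c(M,\C)\to H^*(M,\C)\big).
\end{equation*}

\noindent\textbf{Theorem A.} (Theorems \ref{esa}, \ref{hodge}, \ref{nonabelian} and Lemma \ref{gap}). \emph{Let $\kappa$ be any skew-symmetric integer matrix.}
\begin{enumerate}
\item \emph{$D$ is essentially self-adjoint on smooth sections with compact support away from the collisions.}
\item \emph{For generic $c$ it is Fredholm, $SU(2)_R$ acts trivially on $\HH$, and there is an isomorphism}
\begin{equation*}
\HH\cong H^*_!(M)
\end{equation*}
\emph{under which $2J_3$ is the cohomological degree minus $\dim_\C M$.}
\item \emph{The same isomorphism holds for identical particles: if there are $d_v$ particles of each type $v$, the permutation invariant part of $\HH$ is the interior cohomology of the moduli space of stable representations of dimension vector $(d_v)$.}
\end{enumerate}

For acyclic quivers this is Denef's prediction. In particular $N^{\rm trop}({\bf w})$ is the dimension of a space of $L^2$ solutions of a linear equation, and its Block--G\"ottsche refinement is the $SU(2)_J$-character of that space. For quivers with cycles, part (1) says that scaling solutions require no prescription, and part (2) computes the outcome. For an oriented cycle we recover the description conjectured in \cite{lwy}. The triviality of the $SU(2)_R$ action is known as absence of exotics.

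Put $\Omega(c,y)=\Tr_{\HH}y^{2J_3}$. A subset $A\subset I$ is a system in its own right, with parameters $c^A_i=c_i-m_ic_A/m_A$; we write $\Omega_A$ for its character. Let $|c|^2=\sum c_i^2/m_i$.

\medskip
\noindent\textbf{Theorem B.} (Theorems \ref{index} and \ref{instanton}). \emph{Let $\beta>0$, $|y|=1$, $y^2\neq1$. For every $c$, generic or not, the pointwise trace of $(-1)^{2R_3}y^{2(J_3-R_3)}e^{-\beta H}$ is absolutely integrable, and its integral is the Laurent polynomial}
\begin{equation}\label{average}
\II_\beta(c,y)=\Big(\frac\beta\pi\Big)^{\frac{n-1}2}\int_{c'_I=0}\Omega(c',y)\,e^{-\beta|c'-c|^2}dc'.
\end{equation}
\emph{Suppose that $c_A/m_A\ne c_B/m_B$ for disjoint nonempty $A,B$, and put $Z_i=m_i\exp\big(i\sqrt{\beta/\pi R}\;c_i/m_i\big)$. Then, with $\bullet$ denoting the tree with the single vertex $I$,}
\begin{equation}\label{treesum}
\II_\beta(c,1)=\lim_{R\to\infty}\frac1{\G_\bullet}\sum_{P}\prod_{A\in P}\Omega_A(c^A,1)\sum_{T\text{ on }P}\G_T .
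\end{equation}

\noindent The term $T=\bullet$ in \eqref{treesum} is $\dim\HH$, so the other trees give exactly the contribution of the continuum. Formula \eqref{average} is the one predicted in \cite{pr}, and \eqref{treesum} is the non-relativistic limit of the conjecture of \cite{amnp}.

\begin{rmk}
We use the flat kinetic term throughout. Theorem A(3) concerns dimension vectors for which $c$ is generic, and Theorem B concerns distinguishable particles. We make no claim about the relativistic index of \cite{amnp}. We count states without the sign $(-1)^{2J_3}$, and correspondingly omit the quadratic refinement used in \cite{gmn}.
\end{rmk}

\begin{exm}
Let $n=2$ and $\kappa=\kappa_{12}>0$. Then $M=\mathbb P^{\kappa-1}$ for $c_1>0$, and $M$ is empty for $c_1<0$. So a multiplet of spin $(\kappa-1)/2$ disappears at the wall. With $\xi=c_1\sqrt{1/m_1+1/m_2}$, the two terms of \eqref{treesum} are
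\begin{equation*}
\frac\kappa2(1+\sgn\xi)\quad\text{and}\quad\frac\kappa2\big(\operatorname{erf}(\sqrt\beta\,\xi)-\sgn\xi\big),
\end{equation*}
in agreement with \cite{pioline}. For $\kappa=1$ the jump of the second term is the tropical line of \cite{fs}.
\end{exm}

In section \ref{chargeSection} we study the operator near collisions. The main point is that a unitarity bound for the superconformal symmetry excludes all small eigenvalues on the link of a collision, whatever $\kappa$ is. The same bound gives a local vanishing theorem. In section \ref{boundSection} we use this to find generators of $\HH$, and we identify their pairing with a Jeffrey--Kirwan residue. Section \ref{indexSection} contains the proof of Theorem B.

\section{The supercharges}\label{chargeSection}

Put $k=n-1$ and $V=\R^I/\R(1,\dots,1)$. We identify $V$ with $\{\sum m_it_i=0\}$ and give it the norm $|t|^2=\sum m_it_i^2$. Then $c\in V^*$, and $c_A=c\cdot1_A$, where $1_A\in V$ is the class of the indicator function. Writing $\R^3=\R\times\C$, the configuration space is $X=V\times V_\C$, with points $x=(t,w)$. We set $r=|x|$, $x_{ij}=x_i-x_j=(t_{ij},w_{ij})$ and $r_{ij}=|x_{ij}|$. Let $X^\circ$ be the open set where all $r_{ij}$ are nonzero. For an arrow $a\colon i\to j$ we write $w_a=w_{ij}$, and similarly for other vectors.

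A total order $\pi$ on $I$, denoted by $\succ$, defines a chamber $O_\pi=\{t_{ij}>0\text{ for }i\succ j\}\subset V$ and an open set $X_\pi=\{r_{ij}+t_{ij}>0\text{ for }i\succ j\}$. The $X_\pi$ cover $X^\circ$. We define a hermitian line bundle $L$ on $X^\circ$ by frames $s_\pi$ on $X_\pi$, with
\begin{equation}\label{frames}
|s_\pi|^2=\prod_{i\succ j}(r_{ij}+t_{ij})^{\kappa_{ij}},\qquad \frac{s_\pi}{s_{\pi'}}=\frac{e_\pi}{e_{\pi'}},\qquad e_\pi=\prod_{a\colon i\to j,\ i\succ j}w_a .
\end{equation}
This is the tensor product over all arrows of the pullbacks by $x_a$ of the Dirac monopole bundle on $\R^3\setminus0$. Indeed, writing $(t,w)=(|z_1|^2-|z_2|^2,2z_1\bar z_2)$, sections of the latter are functions of $z\in\C^2\setminus0$ of weight one under $U(1)$, and the two frames are $\sqrt2z_1$ and $1/(\sqrt2\bar z_2)$.

By a \emph{form} we mean an $L$-valued differential form on $X^\circ$, taken modulo the $dw_i$. A \emph{test form} is smooth with compact support in $X^\circ$. In orthonormal coordinates $t^\mu,w^\mu$ put $\theta_\mu=dt^\mu\wedge$ and $\eta_\mu=\frac12d\bar w^\mu\wedge$, and declare $dt^\mu,\frac12d\bar w^\mu$ to be orthonormal. For $v\in V$ put $\theta_v=\sum v^\mu\theta_\mu$. The transition functions are holomorphic in $w$, so we may define
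\begin{equation*}
\dd(\omega s_\pi)=(d\omega)s_\pi,\qquad Q=e^{-c\cdot t}\,\dd\,e^{c\cdot t},\qquad D=Q+Q^*,\qquad H=D^2.
\end{equation*}
We write $D_0,H_0$ for $D,H$ at $c=0$. In the unit frame $s_\pi/|s_\pi|$ we have $Q=e^{-W}de^W$, where
\begin{equation}\label{W}
W=c\cdot t-\frac12\sum_{i\succ j}\kappa_{ij}\log(r_{ij}+t_{ij}).
\end{equation}
Hence, with $\nabla$ the monopole connection,
\begin{equation*}
Q=\sum_\mu\theta_\mu(\nabla_{t^\mu}+U_\mu)+2\eta_\mu\nabla_{\bar w^\mu},\qquad U(v)=c\cdot v-\sum_{i<j}\frac{\kappa_{ij}v_{ij}}{2r_{ij}}.
\end{equation*}
Squaring gives
\begin{equation}\label{bochner}
H=\nabla^*\nabla+|U|^2+\sum_{i<j}C_{ij}.
\end{equation}
Here $C_{ij}$ is linear in the Hessian of the $(ij)$ term of $W$, and quadratic in $dt_{ij}\wedge$, $d\bar w_{ij}\wedge$ and their adjoints. Formula \eqref{bochner} remains valid if that term of $W$ is replaced by any real function of $x_{ij}$. Denef's Hamiltonian, with the centre of mass removed, is $H/2$.

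The group $SU(2)_J$ acts by rotating $X$ and $(L,\nabla)$, with each $(\theta_\mu,\eta_\mu)$ a doublet of weights $\pm\frac12$. The frame $s_\pi$ has $J_3$-weight $\frac12\sum_{i\succ j}\kappa_{ij}$, which by \eqref{frames} is also its degree of homogeneity. The commuting group $SU(2)_R$ is generated by $R_+=\sum\theta_\mu\eta_\mu$ and its adjoint, and $R_3=(p-k)/2$ on forms of degree $p$. Let $G=SU(2)_J\times SU(2)_R$. We label its irreducible representations by spins $(j,\rho)$, and set
\begin{gather*}
\J=J_3-R_3,\qquad N=J_3-3R_3,\qquad \E=r\nabla_r+\tfrac{3k}2,\\
\epsilon=[Q,\tfrac12r^2]=\sum t^\mu\theta_\mu+w^\mu\eta_\mu,\qquad\iota=\epsilon^*.
\end{gather*}
The operator $\E$ generates the unitary dilations, and $\{\epsilon,\iota\}=r^2$.

\begin{lem}\label{algebra}
The following hold as identities of differential operators on $X^\circ$.
\begin{enumerate}
\item The $SU(2)_J$-conjugates of $D$ span a representation $(\frac12,\frac12)$ of $G$, with highest weight vector $Q$. The operator $H$ commutes with $G$, and $Q$ commutes with $\J$.
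\item $\{Q,\iota\}=\E-N+c\cdot t$. Hence $\{D,\epsilon+\iota\}=2(c\cdot t-N)$ and $\{D,\epsilon-\iota\}=-2\E$.
\item $\{D,\theta_v+\theta_v^*\}=2U(v)$.
\end{enumerate}
\end{lem}
\begin{proof}
In terms of Pauli matrices, $Q$ is the first entry of the $SU(2)_J$-doublet
\begin{equation*}
(Q,\widetilde Q)=\sum_\mu(\theta_\mu,\eta_\mu)(U_\mu+\vec\sigma\cdot\vec\nabla_\mu),
\end{equation*}
and $[R_+,Q^*]=-\widetilde Q$. So $Q,\widetilde Q,Q^*,\widetilde Q^*$ span a copy of $(\frac12,\frac12)$, which is also spanned by the rotations of $Q+Q^*$. The anticommutator is an equivariant map on the symmetric square $(1,1)\oplus(0,0)$. It kills $(1,1)$ because $Q^2=0$, so $H=\{Q,Q^*\}$ is invariant.

For (2), let $n_\theta,n_\eta$ count the factors $dt,d\bar w$. In the frame $s_\pi$, both $\{\dd,\iota\}$ and $\E-N$ are equal to $t\cdot\partial_t+2\bar w\cdot\partial_{\bar w}+n_\theta+2n_\eta$. The other two formulae follow by taking adjoints, since $\{Q,\epsilon\}=0$. Finally $\{Q,\theta_v^*\}=\nabla_v+U(v)$ gives (3).
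\end{proof}

\begin{rmk}
At $c=0$ these relations are part of a superconformal algebra $D(2,1;\alpha)$, familiar in the case of one three-dimensional multiplet \cite{ikl}. The inequality \eqref{unitarity} below is one of its unitarity bounds. We combine it with an induction over cones in the manner of Cheeger \cite{cheeger}.
\end{rmk}

A partition of $I$ defines a \emph{block model}, in which we discard the pairings and the collisions between different blocks. Its operator $D_0$ is the graded tensor sum of the operators $D_0$ of the blocks and of a \emph{free} operator, with constant coefficients, on the Euclidean space of their centres of mass.

\begin{thm}\label{esa}
$D$ is essentially self-adjoint on test forms. There is $q<\infty$ such that the Schatten $q$-norm of $1_B(D+i)^{-1}$ is bounded uniformly over all unit balls $B\subset X$, and locally uniformly in $c$.
\end{thm}
\begin{proof}
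Since $D-D_0$ is bounded we may take $c=0$. Let $\LL$ be the Friedrichs extension of $\frac12(H_0+r^2)$. We prove by induction on $n$ the statement
\begin{itemize}
\item[$(*)$] $D_0$ is essentially self-adjoint, and $(\LL+1)^{-1}$ lies in a Schatten class.
\end{itemize}
It is trivial for $n=1$, it holds for free operators, and it is preserved by graded tensor sums. So we may assume it for all block models with at least two blocks.

\medskip\noindent\textbf{The operator on the link.} Near a point $x\neq0$ of $X$, partition the particles according to their positions at $x$. The monopole bundles joining different blocks are smooth there, so $D_0$ differs from the block model by a bounded endomorphism. A partition of unity now gives two facts about forms $\psi$ with $\psi,D_0\psi\in L^2$ and with support in a fixed compact subset of $X\setminus0$. They are graph limits of test forms, and their embedding in $L^2$ is of Schatten class.

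Multiplying by $r^{(3k-1)/2}$, identify $L^2(X)$ with $L^2(\R_{>0},dr)\otimes L^2(\Sigma)$, where $\Sigma=\{r=1\}$. Then
\begin{equation*}
D_0=\gamma\Big(\partial_r-\frac Sr\Big),\qquad\gamma=\frac{\epsilon-\iota}r,\qquad\gamma^2=-1,\qquad\gamma^*=-\gamma,
\end{equation*}
for a first order operator $S$ on $\Sigma\cap X^\circ$, and $\E=r\partial_r+\frac12$. The identity $\{D_0,r\gamma\}=-2\E$ says that $S\gamma=-\gamma S$. Since $D_0$ is symmetric, so is $S$, and
\begin{equation}\label{radial}
H_0=-\partial_r^2+\frac{(S-\frac12)^2-\frac14}{r^2}.
\end{equation}
If $\phi,S\phi\in L^2(\Sigma)$, apply the two facts above to $\chi(r)\phi$ for a bump function $\chi$, and integrate the approximating test forms against a second bump function of $r$. This shows that $S$ is essentially self-adjoint, with resolvent in a Schatten class.

In particular $(S-\frac12)^2$ is the Friedrichs extension of its restriction to test forms, and by \eqref{radial} it commutes with $G$. Let $E_\nu$ be its eigenspace for the eigenvalue $\nu^2$, $\nu\geq0$. On $L^2(\R_{>0})\otimes E_\nu$ the operator $\LL$ is a radial harmonic oscillator. Its eigenvalues are $\nu+1+2l$ for $l=0,1,\dots$, and its ground state is $r^{\nu+1/2}e^{-r^2/2}$. This proves the second half of $(*)$.

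\medskip\noindent\textbf{The unitarity bound.} Put $\widehat D=D_0+\epsilon+\iota$. By Lemma \ref{algebra}, on test forms
\begin{equation}\label{hatD}
\widehat D^2=H_0+r^2-2N.
\end{equation}
So $\LL\geq N$ on each eigenspace of $N$. The largest value of $N$ on the representation $(j,\rho)$ is $j+3\rho$. Therefore
\begin{equation}\label{unitarity}
\nu+1\geq j+3\rho\qquad\text{whenever $(j,\rho)$ occurs in $E_\nu$.}
\end{equation}

\medskip\noindent\textbf{Absence of small eigenvalues.} Suppose that $S\phi=\lambda\phi$ with $\phi\neq0$ and $|\lambda|<\frac12$. The parity $(-1)^{2R_3}$ commutes with $S$, and $\gamma$ anticommutes with both. Replacing $(\phi,\lambda)$ by $(\gamma\phi,-\lambda)$ if necessary, we may assume that $\phi$ is odd, so that only half-odd spins $\rho$ occur in it. As $\phi\in E_{1/2-\lambda}$, \eqref{unitarity} gives $j+3\rho<2$. Hence $\phi$ is of type $(0,\frac12)$.

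The form $\psi=r^\lambda\phi$ is therefore rotation invariant, and $D_0\psi=0$. By Lemma \ref{algebra}(1) it is killed by all four supercharges, and so are its $SU(2)_R$-translates. We may thus assume in addition that $R_3\phi=-\frac12\phi$. Now $\gamma\phi\in E_{1/2+\lambda}$, and this space contains no spin $\rho\geq1$, again by \eqref{unitarity}. So the component of $\gamma\phi$ with $R_3=-1$ vanishes, that is $\iota\psi=0$. Then
\begin{equation*}
0=\{\dd,\iota\}\psi=(\E-N)\psi=(\lambda+\tfrac12-\tfrac32)\psi,
\end{equation*}
a contradiction. Hence $|S|\geq\frac12$.

\medskip\noindent\textbf{Conclusion.} The eigenvectors of $S$ split $D_0$ into $2\times2$ Dirac systems on $\R_{>0}$, with null solutions $r^{\lambda}$ and $r^{-\lambda}$. Since $|\lambda|\geq\frac12$ these are in the limit point case at $0$, as they are at $\infty$. This proves $(*)$.

For the last claim, take the partition generated by the pairs with $r_{ij}\le C$ at the centre of $B$, where $C$ is a large constant depending on the masses. Near $B$ the operator $D_0$ differs from the block model by a uniformly bounded endomorphism. After translating the blocks, $B$ lies in a fixed compact set. A cutoff function then maps the domain of $D_0$ boundedly into the form domain of $\LL$ for the block model, and $(*)$ applies.
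\end{proof}

We use the same letters for the closures. By cutting off at infinity, $\widehat D$ is also essentially self-adjoint. It follows that $Q$ and $\dd+\epsilon$ each have a unique closed extension to a Hilbert complex, with Laplacians $H$ and $\widehat D^2$ \cite{bl}. In particular we may integrate by parts across the collisions, for forms which lie locally in $L^2$ together with their differentials. Since $H$ is a Friedrichs extension it commutes with $G$.

\begin{lem}\label{vanishing}
Consider a block model with $l\geq1$ blocks. Fix $b>0$ and an eigenvalue of $\J$. The complex of forms $\alpha$ of that weight with $e^{-br^2}\alpha,\,e^{-br^2}\dd\alpha\in L^2$ is exact in all degrees $p\geq\max(n-l,1)$.
\end{lem}
\begin{proof}
By scaling we may take $b=\frac12$. Multiplication by $e^{-r^2/2}$ turns $\dd$ into $\dd+\epsilon$. By \eqref{hatD} its Laplacian is $2(\LL-N)$. This has compact resolvent, because $N=\J-2R_3$ is bounded on the given weight space. So the cohomology is a subspace of $\ker\widehat D$, and $\ker\widehat D$ is the tensor product of the kernels for the factors of the model. For the free factor the kernel lies in degree $0$. It remains to show that for a single block, with $k\geq1$, the kernel lies in degrees less than $k$.

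Let $\widehat D\psi=0$, where $\psi\ne0$ is an eigenvector of $J_3$ and $R_3$; we use the same letters for the eigenvalues. Then $\LL\psi=N\psi$. By \eqref{unitarity} this forces $\psi=r^{\nu+1/2}e^{-r^2/2}\phi$ with $\phi\in E_\nu$ and $\nu+1=N$. We compute
\begin{equation*}
0=\widehat D\psi=\tfrac1r\gamma(\nu+\tfrac12-S)\psi+2\iota\psi .
\end{equation*}
The two terms involve different powers of $r$, so $S\phi=(\nu+\frac12)\phi$ and $\iota\phi=0$. Hence $\epsilon\phi=\gamma\phi$ on $\Sigma$ is a nonzero vector of $E_{\nu+1}$, with weights $(J_3+\frac12,R_3+\frac12)$. Now \eqref{unitarity} gives
\begin{equation*}
N+1=\nu+2\geq(J_3+\tfrac12)+3(R_3+\tfrac12)=N+2+6R_3 .
\end{equation*}
So $R_3<0$, which means $p<k$.
\end{proof}

\section{Bound states and quiver moduli}\label{boundSection}

In this section $c$ is generic and $n\geq2$.

\begin{lem}\label{gap}
$D$ is Fredholm, and there is $\delta>0$ with $e^{\delta r}\psi\in L^2$ for all $\psi\in\HH$. The group $SU(2)_R$ acts trivially on $\HH$, so $\HH$ consists of forms of degree $k$.
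\end{lem}
\begin{proof}
Cover $X\setminus0$ by finitely many open cones, on each of which there is a nonempty proper subset $A$ with $r_{ij}\geq\text{const}\cdot r$ for $i\in A$, $j\notin A$. On such a cone $U(1_A)=c_A+O(1/r)$. For forms supported in it, Lemma \ref{algebra}(3) gives
\begin{equation*}
|1_A|\,\|D\psi\|\,\|\psi\|\geq|\langle\psi,U(1_A)\psi\rangle| .
\end{equation*}
A conical partition of unity has gradients $O(1/r)$. So for some $\delta>0$ we have $\|D\psi\|\geq2\delta\|\psi\|$ for all $\psi$ supported outside a large ball. With the local compactness in Theorem \ref{esa} this gives the Fredholm property. For $\psi\in\HH$, apply the inequality to $\chi e^{\delta\min(r,\Lambda)}\psi$, where $\chi$ cuts off the ball, and let $\Lambda\to\infty$. This gives the decay.

The last claim is a virial argument, similar to that of \cite{hitchin}. Let $\Pi$ be the orthogonal projection on the finite dimensional $G$-module $\HH$. For $\psi\in\HH$ we have $D(\epsilon+\iota)\psi=2(c\cdot t-N)\psi$. Both this and $(\epsilon+\iota)\psi$ lie in $L^2$, so the right hand side is orthogonal to $\HH$. Thus
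\begin{equation*}
\Pi\,(c\cdot t)=J_3-3R_3\qquad\text{on }\HH.
\end{equation*}
Both $\Pi\,(c\cdot t)$ and $J_3$ commute with $SU(2)_R$. Hence so does $R_3$, and $R_3=0$.
\end{proof}

The system $(-\kappa,-c)$ has line bundle $L^{-1}$, with frames $s_\pi^{-1}$. Let $\HH'$ be its kernel. Orient $V$, and let $dw$ be the holomorphic volume form on $V_\C$ given by an oriented basis of the lattice spanned by the $1_A$. The bilinear pairing
\begin{equation*}
(\alpha,\alpha')=\int_X\alpha\wedge\alpha'\wedge dw
\end{equation*}
makes the two Hilbert complexes dual to each other. They are Fredholm, so the pairing of $\HH$ with $\HH'$ is perfect. Notice that $e^{c\cdot t}\psi$ and $e^{-c\cdot t}\psi'$ are $\dd$-closed for $\psi\in\HH$, $\psi'\in\HH'$.

Call a form $\alpha$ \emph{tempered} if $\alpha$ and $\dd\alpha$ lie in $e^{c\cdot t+\varepsilon r}L^2$ for all $\varepsilon>0$. By Lemma \ref{gap}, a closed tempered $k$-form $\alpha$ defines an element $[\alpha]\in\HH$ through
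\begin{equation*}
([\alpha],\psi')=(\alpha,e^{-c\cdot t}\psi'),\qquad\psi'\in\HH'.
\end{equation*}
It vanishes if $\alpha$ is the differential of a tempered form. If $e^{-c\cdot t}\alpha\in L^2$, then $[\alpha]$ is its harmonic projection. For each order $\pi$ choose a $k$-form $\varphi_\pi$ with compact support in $O_\pi$ and integral $1$. For a polynomial $f\in\C[V_\C]$ put
\begin{equation*}
\alpha_{\pi,f}=f(w)\,\varphi_\pi(t)\,s_\pi,\qquad\alpha'_{\pi,f}=f(w)\,\varphi_\pi(t)\,s_\pi^{-1}.
\end{equation*}
These forms are closed and tempered, for the two systems respectively.

On the other side, $M$ is a smooth toric variety. Its cohomology is a quotient of $\C[V_\C]$, with $w_a$ the class of the divisor where the arrow $a$ vanishes.

\begin{thm}\label{hodge}
The rule $[\alpha_{\pi,f}]\mapsto fe_\pi$ defines an isomorphism $\HH\to H^*_!(M)$. It takes $2J_3$ to the degree minus $\dim_\C M$.
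\end{thm}
\begin{proof}
We will show that the two spaces have the same generators and the same pairing.

\medskip\noindent\textbf{Representatives with conical support.} We claim that every weight vector $\psi\in\HH$ can be written as
\begin{equation}\label{conical}
e^{c\cdot t}\psi=\alpha+\dd\sigma,\qquad\alpha,\sigma\in e^{c\cdot t-3\delta r/4}L^2,
\end{equation}
with $\alpha$ of the same weight and supported in $\{c\cdot t\geq\delta r/4\}\cup\{r\leq2\}$. Indeed, on $\{c\cdot t<\delta r/2,\ r>1\}$ put
\begin{equation*}
\sigma_0=-\int_0^\infty e^{s(\E-N)}\,\iota\,e^{c\cdot t}\psi\;ds .
\end{equation*}
The function $h=-c\cdot t+3\delta r/4$ satisfies $h(e^sx)-h(x)\geq(e^s-1)\delta/4$ on this set, and $N$ acts as a scalar. So the integral converges in $e^{-h}L^2$. Since $\{\dd,\iota\}=\E-N$, we have $\dd\sigma_0=e^{c\cdot t}\psi$ there. We take $\sigma=\chi\sigma_0$, where $\chi$ is an axially symmetric cutoff with bounded gradient, equal to $1$ on $\{c\cdot t\leq\delta r/4,\ r\geq2\}$.

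In the same way each weight vector $\psi'\in\HH'$ has a representative $\alpha'$ supported in $\{c\cdot t\leq-\delta r/4\}\cup\{r\le2\}$. It may be used in place of $e^{-c\cdot t}\psi'$ in pairings with closed tempered forms. Its support meets every half-space $\{c\cdot t\geq-C\}$ in a compact set.

\medskip\noindent\textbf{A complex of sheaves on $V$.} Fix an eigenvalue of $\J$. For $O\subset V$ open, let $\A(O)$ consist of the forms $\alpha$ of that weight on $O\times V_\C$ such that, locally in $t$, both $\alpha$ and $\dd\alpha$ lie in $e^{b|w|^2}L^2$ for some $b$. This is a complex of fine sheaves. The hyperplanes $t_{ij}=0$ divide $V$ into faces. We claim that
\begin{equation}\label{stalk}
H^p(\A_{t^0})=0\quad\text{for }p\geq\max(m,1),\text{ if $t^0$ lies in a face of codimension }m.
\end{equation}

The level sets of $t^0$ form a partition with $n-m$ blocks. Over a small ball around $t^0$, the frames \eqref{frames} identify $(L,\dd)$ with the block model, and they change norms by at most a power of $1+|w|$. So we may work in the block model, and translate $t^0$ to $0$. The map $F(t)=\varepsilon t/\sqrt{1+|t|^2}$ is a diffeomorphism from $V$ to the ball of radius $\varepsilon$. Acting trivially on $w$, it preserves the sets $X_\pi$ and the transition functions, so it lifts to $L$ and commutes with $\dd$. Since $|t_{ij}\,\partial_{t_{ij}}\log(r_{ij}+t_{ij})|\le1$, it distorts norms by at most a constant times a power of $1+|t|$. Thus, for small $\varepsilon$, a closed germ pulls back to a closed form in $e^{br^2}L^2(X)$. Lemma \ref{vanishing} provides a primitive, which we transport back by $F$. This proves \eqref{stalk}.

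On a chamber $O_\pi$ the closed sections of degree $0$ are $f(w)s_\pi$, with $f$ holomorphic and of fixed weight, hence a homogeneous polynomial. So there $\A$ is quasi-isomorphic to the de Rham complex of $O_\pi$ with coefficients in these polynomials.

\medskip\noindent\textbf{The classes $[\alpha_{\pi,f}]$ span $\HH$.} Let $\Phi$ be the family of closed subsets of $V$ on which $c\cdot t$ is bounded below. It is paracompactifying, so the sections of $\A$ with supports in $\Phi$ compute its hypercohomology. Let $Y$ be the union of the hyperplanes $t_{ij}=0$. There is an exact sequence
\begin{equation*}
\bigoplus_\pi\mathbb H^k_{\Phi|O_\pi}(O_\pi,\A)\to\mathbb H^k_\Phi(V,\A)\to\mathbb H^k_\Phi(Y,\A|_Y),
\end{equation*}
where $\Phi|O_\pi$ consists of the members of $\Phi$ contained in $O_\pi$. By \eqref{stalk} the $p$-th cohomology sheaf of $\A|_Y$ is supported on a polyhedron of dimension at most $k-p-1$. Hence the last group vanishes.

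The extreme rays of $O_\pi$ are spanned by vectors $1_A$, on which $c$ is nonzero. If $c$ is negative on all of them, the members of $\Phi|O_\pi$ are compact, and the summand for $\pi$ is spanned by the $\alpha_{\pi,f}$. Otherwise $c\cdot v>0$ for an extreme vector $v$. Then any $k$-form $\varphi$ with support in $\Phi|O_\pi$ has the primitive $\int_0^\infty(i_v\varphi)(t-sv)\,ds$, whose support is again in $\Phi|O_\pi$, and the summand is zero.

It follows that the form $\alpha$ in \eqref{conical} equals $\sum_\pi\alpha_{\pi,f_\pi}+\dd\sigma_1$, where $\sigma_1$ is a section of $\A$ supported in a half-space $\{c\cdot t\geq-C\}$. We have no control on the growth of $\sigma_1$, but none is needed: its support meets that of $\alpha'$ in a compact set, so $(\dd\sigma_1,\alpha')=0$. Therefore $(\psi,\psi')=\sum_\pi([\alpha_{\pi,f_\pi}],\psi')$ for all $\psi'$, and $\psi=\sum_\pi[\alpha_{\pi,f_\pi}]$. Likewise the $[\alpha'_{\pi,f}]$ span $\HH'$.

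\medskip\noindent\textbf{The pairing.} We recall the Jeffrey--Kirwan residue $\JK$ for the parameter $c$ \cite{bv,sv}. A rational function with poles on the hyperplanes $w_a=0$, for $a$ in a set $E$ of arrows, is a sum of fractions $h/\prod_{a\in T}w_a^{n_a}$, where $h$ is a polynomial, $n_a\ge1$ and $T\subset E$ is a forest. Suppose that $T$ is a spanning tree and that $c\cdot t=\sum_{a\in T}c_at_a$ with all $c_a>0$. Then $\JK$ of the fraction is the coefficient of $\prod w_a^{n_a-1}$ in $h$. In all other cases it is zero. We claim that
\begin{equation}\label{pairing}
([\alpha_{\pi,f}],[\alpha'_{\pi',f'}])=\pm(2\pi i)^k\JK(g),\qquad g=ff'\frac{e_\pi}{e_{\pi'}},
\end{equation}
with a sign depending only on $k$.

Choose a conical partition of unity $\chi_A$ on $V_\C\setminus0$, indexed by the nonempty proper subsets, with $w_{ij}\neq0$ on the support of $\chi_A$ for $i\in A$, $j\notin A$. Let $\tau\colon V_\C\to V$ be the map $|w|\sum_A\chi_A(w)1_A/c_A$, multiplied by a cutoff which vanishes for $|w|\le1$. Then $c\cdot\tau=|w|$ for large $w$, and $\tau_{ij}=0$ on a conical neighbourhood of $w_{ij}=0$.

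For $0\le s\le1$ let $\alpha_s$ be $fs_\pi$ times the pullback of $\varphi_\pi$ by $(t,w)\mapsto t-s\tau(w)$. On its support $c\cdot t$ is bounded below, and $r_{ij}+t_{ij}$ is bounded away from zero for $i\succ j$. So the usual homotopy formula shows that $\alpha_1-\alpha_0$ is the differential of a tempered form. Moreover $e^{-c\cdot t}\alpha_1$ decays exponentially. Define $\alpha_1'$ in the same way, using $-\tau$. The left hand side of \eqref{pairing} is then $(\alpha_1,\alpha_1')$. By integration along the fibres of $(t,w)\mapsto(t-\tau,t+\tau)$, it is an average over $p\in O_\pi$, $p'\in O_{\pi'}$ of
\begin{equation}\label{cycle}
\pm\int_{F^{-1}(0)}g\,dw,\qquad F=2\tau+p-p'.
\end{equation}

Say that a smooth map $F\colon V_\C\to V$ is \emph{$E$-admissible} if $c\cdot F>0$ outside a compact set, and $F_a<0$ on $\{w_a=0\}$ for all $a\in E$. The map in \eqref{cycle} is admissible for the poles of $g$: these are the arrows $i\to j$ with $i\succ j$ in $\pi'$ and $j\succ i$ in $\pi$. Admissible maps form a convex set, and along a segment their zeros stay in a compact set which avoids the poles. So the integral \eqref{cycle} is the same for all admissible $F$ having $0$ as a regular value.

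By partial fractions we may therefore assume that the poles form a forest $T$, and choose a convenient $T$-admissible map. If $T$ spans and all $c_a>0$, take $F_a=|w_a|^2-1$ for $a\in T$. The cycle is a torus and we obtain the iterated residue. The sign is independent of $T$, since reversing the orientation of $V$ reverses both $dw$ and the cycle. In the other cases, by genericity, there is a constant $F$ with $c\cdot F>0$ and $F_a<0$ for $a\in T$, and the cycle is empty. This proves \eqref{pairing}.

\medskip\noindent\textbf{Comparison with $M$.} Let $M_\pi\subset M$ be the locus where all the arrows occurring in $e_\pi$ vanish. The remaining quiver is acyclic, so $M_\pi$ is smooth and projective (or empty), and its class is $e_\pi$. We use two standard facts on toric quotients.

First, $M$ is semiprojective, so its homology is spanned by the compact closures of torus orbits (see \cite{hs}). On such a closure the nonvanishing arrows form an acyclic quiver, so it is cut out in some $M_\pi$ by the vanishing of further arrows. Hence the pushforwards $f\cdot[M_\pi]$ span $H^*_c(M)$. Second, for a polynomial $h$ we have $\int_{M_\pi}h=\JK(he_\pi/\prod_aw_a)$ (see \cite{sv}).

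If $\bar\pi'$ is the opposite order to $\pi'$, then $e_{\pi'}e_{\bar\pi'}=\prod_aw_a$. So the intersection number of $f\cdot[M_\pi]$ and $f'\cdot[M_{\bar\pi'}]$ is $\JK(ff'e_\pi/e_{\pi'})$. By Poincar\'e duality $H^*_!(M)$ is the quotient of $H^*_c(M)$ by the radical of the intersection form. Thus $\HH$ and $H_!^*(M)$ are both the quotient of $\bigoplus_\pi\C[V_\C]$ by the left kernel of the bilinear form $\JK(ff'e_\pi/e_{\pi'})$.

Finally, if there are $e$ arrows then $\dim_\C M=e-k$, and $\alpha_{\pi,f}$ has $J_3$-weight $\deg(fe_\pi)-e/2+k/2$.
\end{proof}

We now allow identical particles. Take a quiver without loops or $2$-cycles, a dimension vector $d$, and a weight $c$ with $c\cdot d=0$ and $c\cdot d'\neq0$ for $0<d'<d$. Let $M_d$ be the moduli space of stable representations. We take $d_v$ particles of equal mass for each vertex $v$, with the induced pairings and parameters. The group $\Sym=\prod_vS_{d_v}$ acts on $X$, on $L$ by permuting the frames $s_\pi$, and on forms by pullback. It commutes with $D$ and $G$.

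\begin{thm}\label{nonabelian}
There is an isomorphism $\HH^{\Sym}\cong H^*_!(M_d)$ taking $2J_3$ to the degree minus $\dim_\C M_d$.
\end{thm}
\begin{proof}
A permutation acts on the orientation of $V$ by its sign. So Theorem \ref{hodge} identifies $\HH^\Sym$ with the anti-invariant part $H^*_!(M)^{\rm sgn}$. We compute this by abelianisation, following \cite{es}.

Let $\mathsf G=\prod_vGL_{d_v}/\C^*$, with diagonal torus $\mathsf T$, and let $\Delta$ be the product of the positive roots, of degree $\ell$. Then $M$ and $M_d$ are quotients by $\mathsf T$ and $\mathsf G$ of open subsets of the same vector space. The $\mathsf G$-stable locus defines an open set $M'\subset M$, with a $\mathsf G/\mathsf T$-bundle $u\colon M'\to M_d$, and $H^*(M')^{\rm sgn}=\Delta\cdot H^*(M_d)$.

Let $\mathfrak a\subset\C[V_\C]$ be the ideal generated by the products $\prod_{a\colon A\to I\setminus A}w_a$ with $c_A>0$. The tautological presentation of \cite[Theorems 5.1 and 8.1]{fr}, after removing the polynomial factor due to the scalars, says that
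\begin{equation*}
H^*(M)=\C[V_\C]/\mathfrak a,\qquad H^*(M_d)=\C[V_\C]^\Sym/\Delta^{-1}\mathfrak a^{\rm sgn}.
\end{equation*}
So $H^*(M)^{\rm sgn}\to H^*(M')^{\rm sgn}$ is an isomorphism. By Poincar\'e duality so is $H_c^*(M')^{\rm sgn}\to H_c^*(M)^{\rm sgn}$. Hence $H^*_!(M)^{\rm sgn}=H^*_!(M')^{\rm sgn}$.

The anti-invariant parts of $H^*_c(\mathsf G/\mathsf T)$ and $H^*(\mathsf G/\mathsf T)$ are lines in the middle degree $2\ell$. The natural map between them is given by the self-intersection $\pm|\Sym|$ of the compact flag manifold, so it is nonzero. Thus $(Ru_!\C)^{\rm sgn}\to(Ru_*\C)^{\rm sgn}$ is an isomorphism between two copies of $\C[-2\ell]$, and $H^{*+2\ell}_!(M')^{\rm sgn}=H^*_!(M_d)$. The gradings agree since $\dim M=\dim M_d+2\ell$.
\end{proof}

\begin{exm}
Let ${\bf w}=({\bf w}_1,{\bf w}_2)$ be a tropical degree as in \cite{fs}, with $(|{\bf w}_1|,|{\bf w}_2|)$ primitive. Take one particle for each entry, with $\kappa_{1i,2j}=w_{1i}w_{2j}$ and no other pairings, and with $c_{1i}=w_{1i}|{\bf w}_2|$, $c_{2j}=-w_{2j}|{\bf w}_1|$. The Euler characteristic of $M$ is $N^{\rm trop}({\bf w})$ \cite{rsw}, and its symmetrised Poincar\'e polynomial is the Block--G\"ottsche count \cite{fs2}. So these are $\dim\HH$ and $\Omega(c,y)$. For instance the count $N^{\rm trop}(1+1,1+2)=8$ of \cite{fs} comes from a $\mathbb P^1$-bundle over $\mathbb P^1\times\mathbb P^1$. The four dyons have one multiplet of bound states of spin $\frac32$ and two of spin $\frac12$.
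\end{exm}

\begin{exm}
Take an oriented cycle with $\kappa_1,\dots,\kappa_n$ arrows on its sides. For generic $c$, after a cyclic relabelling, $M$ is the total space of $\mathcal O(-h)^{\oplus\kappa_n}$ over $\mathbb P=\prod_{i<n}\mathbb P^{\kappa_i-1}$, where $h$ is the sum of the hyperplane classes. Hence
\begin{equation*}
\HH\cong H^*(\mathbb P)/\operatorname{Ann}(h^{\kappa_n}).
\end{equation*}
The Higgs branch for a generic potential is a complete intersection of $\kappa_n$ divisors of class $h$. By the Lefschetz theorems, the quotient above is the image of $H^*(\mathbb P)$ in its cohomology. This is the description conjectured in \cite{lwy}. For $n=3$, when the $\kappa_i$ satisfy the triangle inequalities, we find with $s=\kappa_1+\kappa_2-\kappa_3$
\begin{equation*}
(y-y^{-1})^2\,\Omega=y^s+y^{-s}-\begin{cases}2&s\text{ even},\\ y+y^{-1}&s\text{ odd}.\end{cases}
\end{equation*}
The last term is the correction postulated in \cite{mps}.
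\end{exm}

\section{Instanton corrections and the Witten index}\label{indexSection}

Now $c$ is arbitrary. Fix $y$ with $|y|=1$, $y^2\neq1$, and put
\begin{equation*}
\Str(K)=\Tr\big((-1)^{p-k}y^{2\J}K\big),\qquad[\kappa]_y=\frac{y^\kappa-y^{-\kappa}}{y-y^{-1}}.
\end{equation*}
The operator $y^{2\J}$ commutes with $D$ and with all $\theta_v,\theta_v^*$, and it covers a rotation whose fixed locus is $w=0$. The heat operator is not of trace class, so we need a cancellation in the supertrace along this locus. For $t\in V$, let $g_1\geq\dots\geq g_k$ be the gaps between consecutive values of the $t_i$, listed by size.

\begin{lem}\label{trace}
Let $F$ be a Schwartz function and $B$ the unit ball with centre $(t,w)$. Let $\Xi_0$ be a function, and $\Xi_1$ the symbol of $D$ evaluated on a covector field, both bounded by $1$ and supported in $B$. Then for $e=0,1$ the operator $\Xi_eD^eF(H)$ is of trace class, and for every $b$
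\begin{equation*}
|\Str(\Xi_eD^eF(H))|\leq C\,(1+|w|)^{-b}\prod_{s>e}(1+g_s)^{-2}.
\end{equation*}
The constant $C$ is bounded by a Schwartz seminorm of $F$, locally uniformly in $c$.
\end{lem}
\begin{proof}
A partition of unity in the Fourier variable gives $F(\lambda^2)=\sum_{\Lambda\geq1}F_\Lambda(\lambda^2)$, where $F_\Lambda(\lambda^2)$ has Fourier transform supported in $[-\Lambda,\Lambda]$, and $F_\Lambda$ is a Schwartz function whose seminorms decay faster than any power of $\Lambda$. So it is enough to treat $F_\Lambda$, allowing the loss of a power of $\Lambda$. By finite propagation speed the supertrace vanishes unless $|w|\le C\Lambda$, and it depends only on $D$ within distance $\Lambda+1$ of $B$.

\medskip\noindent\textbf{Separating the clusters.} Call a gap \emph{large} if it exceeds $C\Lambda$, for a suitable $C$. The large gaps divide the particles into clusters. If $i\succ j$ lie in different clusters, let $\ell_{ij}$ be the value of $t_{ij}$ at the centre of $B$. In the $(ij)$ term of \eqref{W} replace $t_{ij}$ by $\ell_{ij}h(t_{ij}/\ell_{ij})$, also inside $r_{ij}$. Here $h\geq\frac14$ is a fixed smooth function, constant on $\R_{\le0}$ and equal to the identity on $[\frac12,\infty)$. This does not change the supertrace. The new $D$ is a uniformly bounded perturbation of a block model, and in \eqref{bochner} we now have $\|C_{ij}\|\le C\ell_{ij}^{-2}$ for these pairs.

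Multiply each of these $C_{ij}$ by a parameter $u_{ij}\in[0,1]$, obtaining an operator $H(u)$, and put $\Psi(u)=\Str(\Xi_eD^eF_\Lambda(H(u)))$. We claim that
\begin{equation}\label{derivatives}
|\partial^\alpha\Psi|\le C_\alpha\prod\ell_{ij}^{-2\alpha_{ij}},
\end{equation}
with $C_\alpha$ bounded by a seminorm of $F_\Lambda$. Let $\mathcal R=(H(u)+\mu)^{-1}$, with $\mu$ large, and let $\omega=(1+\operatorname{dist}(\cdot,B))^{3k+1}$. Conjugation by $\omega^l$ is a lower order perturbation of the quadratic form of $H(u)$, so $\omega^{-l}\mathcal R\omega^l$ maps $L^2$ boundedly to the domain of $D$. Summing the estimate of Theorem \ref{esa} over unit balls, we see that $\omega^{-l-1}\mathcal R\omega^l$ has bounded Schatten $q$-norm, where we may take $q$ to be an integer. By H\"older's inequality, for bundle endomorphisms $K_l$,
\begin{equation}\label{holder}
\|1_BD^e\mathcal RK_1\mathcal R\cdots K_q\mathcal R\|_1\le C\prod\|K_l\| .
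\end{equation}
Write $F_\Lambda(H(u))=\mathcal R^{q+1}\widetilde F(H(u))$. The derivatives of the second factor are bounded in operator norm by Fourier inversion and Duhamel's formula. Together with \eqref{holder} this gives \eqref{derivatives}, and the trace class property.

\medskip\noindent\textbf{The cancellation.} Suppose that $g_1,\dots,g_s$ are large. Each of these gaps determines the vector $v=1_A$, where $A$ is the set of particles above it. The corresponding $\theta_v,\theta_v^*$ generate a Clifford algebra on $2s$ generators. The supertrace vanishes on operators of degree less than $2s$ in this algebra.

Let $\mathcal P_s$ be the set of pairs separated by one of these $s$ gaps. By \eqref{bochner}, if $u_{ij}=0$ for all pairs in $\mathcal P_s$ then $H(u)$ commutes with the Clifford algebra. A derivative in one of these $u_{ij}$ raises the degree by at most $2$, the other derivatives do not raise it, and $\Xi_eD^e$ has degree at most $2e$. So at such points
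\begin{equation}\label{order}
\partial^\alpha\Psi=0\quad\text{unless}\quad\sum_{\mathcal P_s}\alpha_{ij}\geq s-e .
\end{equation}
Expand $\Psi(1,\dots,1)$ by Taylor's formula at $0$ in each variable in turn, with integral remainder of order $k$. Each term is an average of some $\partial^\alpha\Psi$ over points where $u_{ij}=0$ whenever $\alpha_{ij}<k$. So in a nonzero term the inequality in \eqref{order} holds for every large gap $g_s$. Since $\ell_{ij}\geq g_s$ on $\mathcal P_s$, \eqref{derivatives} bounds the term by $C\prod g_s^{-2}$, the product being over the large gaps with $s>e$. The remaining gaps cost a power of $\Lambda$.
\end{proof}

The bound for $e=0$ is summable over a lattice of unit balls. So $\chi\mapsto\Str(\chi e^{-\beta H})$ is a finite measure on $X$, and we define $\II_\beta(c,y)$ to be its total mass.

The argument for \eqref{holder}, applied to the resolvent of $D$, also shows that $1_BD^eF(H)$ varies continuously in trace norm when a bounded symmetric endomorphism is added to $D$. By dominated convergence $\II_\beta$ is continuous in $c$. By finite propagation speed, the local traces also converge if the endomorphism only tends to zero uniformly on bounded sets.

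\begin{thm}\label{index}
Formula \eqref{average} holds for all $c$. Moreover, if $I=A\sqcup B$ and $c_A$ changes from negative to positive at a point lying on no other wall, then $\Omega$ jumps by
\begin{equation}\label{primitive}
[\kappa_{AB}]_y\,\Omega_A(c^A,y)\,\Omega_B(c^B,y).
\end{equation}
\end{thm}
\begin{proof}
We argue by induction on $n$; for $n=1$ we have $\II_\beta=\Omega=1$. As in the Callias index theorem \cite{callias}, we express $\partial_\beta\II_\beta$ as a flux at infinity. Let $\chi_\Lambda=\chi(r/\Lambda)$ for a cutoff $\chi$ equal to $1$ near $0$. Since $D$ is odd,
\begin{equation}\label{transgression}
\Str(\chi_\Lambda HF(H))=-\tfrac12\Str([D,\chi_\Lambda]DF(H)).
\end{equation}
Here $[D,\chi_\Lambda]=O(1/\Lambda)$, and $g_1=O(\Lambda)$ on its support. So by Lemma \ref{trace} with $e=1$, the right hand side is bounded by a seminorm of $F$, uniformly in $\Lambda$. Moreover the points at distance more than $b$ from all the rays $\R_{>0}1_A\times\{0\}$ contribute $O(1/b)$.

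If $c$ is generic, $0$ is at most an isolated point of the spectrum of $H$. Then $e^{-\beta H}=\Pi+HF_\beta(H)$, where $F_\beta\to0$ in the Schwartz space as $\beta\to\infty$. Hence
\begin{equation}\label{limit}
\lim_{\beta\to\infty}\II_\beta(c,y)=\Str\Pi=\Omega(c,y).
\end{equation}

Next take $F(H)=e^{-\beta H}$ and consider the ray through $v=1_A/|1_A|$. Put $B=I\setminus A$ and $\xi_A=c\cdot v$. Far out along the ray, in the unit frames, $D$ converges uniformly on bounded sets to the graded sum of the operators of $A$ and $B$, with parameters $c^A,c^B$, and of the free operator
\begin{equation*}
(\theta_v-\theta_v^*)\partial_v+\xi_A(\theta_v+\theta_v^*)+D_w
\end{equation*}
for the relative position, where $D_w$ acts in the relative $w$-plane. The frames of the monopoles joining $A$ to $B$ contribute a factor $y^{\kappa_{AB}}$ to $y^{2\J}$.

To leading order $[D,\chi_\Lambda]=(\partial_v\chi_\Lambda)(\theta_v-\theta_v^*)$, and $\partial_v\chi_\Lambda$ integrates to $-1$ along the ray. Only the term $\xi_A(\theta_v+\theta_v^*)$ of $D$ survives the supertrace over $\theta_v$, and it gives $2\xi_A$. The heat kernel along the ray gives $e^{-\beta\xi_A^2}/\sqrt{4\pi\beta}$. The $w$-plane gives
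\begin{equation*}
\frac{y-y^{-1}}{|1-y^2|^2}=-\frac1{y-y^{-1}},
\end{equation*}
and the two blocks give their own indices $\II^A_\beta$, $\II^B_\beta$. We let $\Lambda\to\infty$ and then $b\to\infty$ in \eqref{transgression}, and combine the rays for $A$ and $B$. The result is
\begin{equation}\label{ode}
\partial_\beta\II_\beta(c)=\sum_{\{A,B\}}[\kappa_{AB}]_y\,\frac{\xi_Ae^{-\beta\xi_A^2}}{\sqrt{4\pi\beta}}\;\II_\beta^A(c^A)\,\II^B_\beta(c^B),
\end{equation}
summed over the unordered partitions of $I$ into two blocks.

Integrate \eqref{ode} over $[1,\infty)$ and use \eqref{limit}. This expresses $\Omega(c)$ as the continuous function $\II_1(c)$ plus a sum of integrals. Near a point lying only on the wall $c_A=0$, all the integrals are continuous except the one for $\{A,B\}$. For that one, $c^A$ and $c^B$ are generic, so by induction $\II^A_\beta\II^B_\beta\to\Omega_A\Omega_B$ locally uniformly. Since
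\begin{equation*}
\int_0^\infty\frac{\xi e^{-\beta\xi^2}}{\sqrt{4\pi\beta}}\,d\beta=\tfrac12\sgn\xi,
\end{equation*}
we obtain \eqref{primitive}.

Let $\widetilde\II_\beta(c)$ be the right hand side of \eqref{average}. It depends only on $\sqrt\beta\,c$, so $\partial_\beta\widetilde\II_\beta=\frac1{2\beta}c\cdot\nabla_c\widetilde\II_\beta$. By \eqref{primitive} the gradient of $\Omega$ is a sum of measures on the walls, and on each wall the Gaussian factorises. It follows that $\widetilde\II_\beta$ satisfies \eqref{ode}. It also satisfies \eqref{limit}. So $\widetilde\II_\beta=\II_\beta$ for generic $c$, and by continuity for all $c$.
\end{proof}

It remains to compare \eqref{average} with the instanton corrections. The relation between such contour integrals and Gaussian averages of signs is the one used for generalised error functions in \cite{ap}, and \eqref{signs} below is a variant of the wall-crossing formula of Joyce and Song \cite{js}.

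\begin{thm}\label{instanton}
Under the hypotheses of Theorem B, formula \eqref{treesum} holds.
\end{thm}
\begin{proof}
Both sides depend only on $\sqrt\beta\,c$, so we take $\beta=\pi$. We set $y=1$ and drop it from the notation. Let $\phi\in V$ be the vector $\phi_i=c_i/m_i$. For a partition $P$, let $V_P\subset V$ consist of the vectors constant on the blocks, and let $\phi_P$ be the orthogonal projection of $\phi$ to $V_P$.

Orient the edges of a tree $T$ on $P$. For an edge $e\colon A\to B$ put $\kappa_e=\kappa_{AB}$, and for $u\in V_P$ let $u_e$ be its value on $A$ minus its value on $B$. We write $\phi_e=(\phi_P)_e$, which is nonzero by assumption. For $c'\in V^*$ and $u\in V_P$ we have $c'\cdot u=\sum_ec'_eu_e$, where $c'_e$ is the sum of the $c_i'$ on the side of $e$ containing $A$.

In \eqref{correction} substitute $\z_A=-e^{u/\sqrt R}$, with one variable $u$ for each block. The exponent for the block $A$ becomes $-2\pi R\sum_{i\in A}m_i\cosh((u-i\phi_i)/\sqrt R)$. The contours stay a bounded distance apart, so dominated convergence applies. The integral over the centre of mass cancels against $\G_\bullet$, and we get
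\begin{align*}
\lim_{R\to\infty}\frac{\G_T}{\G_\bullet}&=\int_{V_P+i\phi_P}e^{-\pi\langle u,u\rangle+2\pi i\,c\cdot u}\prod_e\frac{\kappa_e\,du_e}{2\pi i\,u_e}\\
&=\int_{V^*}e^{-\pi|c'-c|^2}\prod_e\frac{\kappa_e}2(\sgn c'_e-\sgn\phi_e)\,dc' .
\end{align*}
Here $\langle u,u\rangle$ is complex bilinear. The second equality follows from Fubini's theorem and the formula
\begin{equation*}
\int_\R\tfrac12(\sgn s-\sgn\operatorname{Im}u)\,e^{-2\pi isu}\,ds=\frac1{2\pi iu}.
\end{equation*}
By \eqref{average} it is now enough to prove that, for generic $c'$,
\begin{equation}\label{signs}
\Omega(c')=\sum_P\prod_{A\in P}\Omega_A(c^A)\sum_{T}\prod_e\frac{\kappa_e}2(\sgn c'_e-\sgn\phi_e).
\end{equation}

We use induction on $n$. When $c'$ crosses the wall of a partition $I=I_1\sqcup I_2$, the terms which jump are those with an edge whose removal separates $I_1$ from $I_2$. For fixed trees on the two sides, the sum over the possible edges is $\kappa_{I_1I_2}$. So by induction the right hand side of \eqref{signs} has the jump \eqref{primitive}, and the difference of the two sides is constant.

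Finally take $c'=c$. If $P$ has more than one block then $\sum_ec_e\phi_e=|\phi_P|^2>0$. So some edge has $\sgn c_e=\sgn\phi_e$, and the term vanishes. The remaining term is $\Omega(c)$.
\end{proof}

\end{document}
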